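\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\E{\mathbb E}
\newcommand\XX{\mathbb X}
\newcommand\calH{\mathcal H}
\newcommand\calL{\mathcal L}
\newcommand\jj{\mathbf j}
\newcommand\TT{\mathbf T}
\newcommand\intd{\mathop{}\!\mathrm{d}}
\newcommand\dlog[1]{\frac{\intd #1}{#1}}
\newcommand\av[1]{\langle #1\rangle}
\newcommand\restrict[2]{#1{\mathbin\upharpoonright}_{#2}}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\dom{dom}

\title{Alberti representations and slices of measures\\ on metric spaces}
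\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ be a finite measure on a complete separable metric space with $n$ Alberti representations that are independent with respect to a Lipschitz map $\varphi$ into $\R^n$.
We prove that, at almost every point and at every small scale $r$, the measure of a ball is comparable to $r^n$ times the measure of a ball of comparable radius in the slice of $\mu$ along $\varphi$.
No hypothesis on densities, doubling or Hausdorff measure is made.
It follows that the $n$-rectifiable part of $\mu$ is exactly the atomic part of its slices.
This removes the finiteness of $\calH^n$ from the rectifiability theorem of Bate and Weigt and extends their density theorem to all dimensions $n+s$, $s\geq0$.
\end{abstract}

\section{Introduction}

A finite Borel measure $\mu$ on a metric space $X$ is \emph{$n$-rectifiable} if $\mu\ll\calH^n$ and $\mu$ is concentrated on countably many Lipschitz images of subsets of $\R^n$.
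Such a measure can be decomposed into curves in $n$ different ways.
A decomposition of this kind is an \emph{Alberti representation}: a finite measure $\eta$ on the curve fragments in $X$ with
\[
\mu\ll\int\restrict{\calH^1}{\gamma}\intd\eta(\gamma).
\]
Given a Lipschitz map $\varphi\colon X\to\R^n$, one calls $n$ representations \emph{$\varphi$-independent} if $\varphi$ sends their fragments in linearly independent directions (Definition~\ref{def-AR}).

Independent representations alone do not force rectifiability.
For instance, the product of Lebesgue measure on $[0,1]^n$ with any finite measure has $n$ of them.
Bate and Li \cite{BL} proved that they do force it when the lower and upper $n$-dimensional densities of $\mu$ are positive and finite.
Bate and Weigt \cite[Theorem~1.1]{BW} removed the assumption on the lower density: if $\calH^n(E)<\infty$ and $\restrict{\calH^n}{E}$ has $n$ independent Alberti representations, then $E$ is $n$-rectifiable.
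Their result also covers measures of positive upper $n$-density, and this is the most general criterion that we know of (see its recent use in \cite{Bat26}).
All of these results assume that $\mu$ is $n$-dimensional to begin with.

This article describes an \emph{arbitrary} measure with $n$ independent Alberti representations.
By De Philippis, Marchese and Rindler \cite{DR,DMR}, such a measure satisfies $\varphi_\#\mu\ll\calL^n$.
It therefore disintegrates as
\begin{equation}\label{slices}
\mu=\int_{\R^n}\mu_y\intd y,
\end{equation}
where the \emph{slice} $\mu_y$ is a finite measure concentrated on $\varphi^{-1}(y)$.

\begin{theorem}\label{thm-rect}
Let $X$ be a complete separable metric space, let $\varphi\colon X\to\R^n$ be Lipschitz and let $\mu$ be a finite Borel measure with $n$ $\varphi$-independent Alberti representations. Set
\[
R=\{x\in X:\mu_{\varphi(x)}(\{x\})>0\}.
\]
Then $\restrict\mu R$ is $n$-rectifiable, and $\mu(E\setminus R)=0$ for every Borel set $E$ of $\sigma$-finite $\calH^n$ measure.
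In particular, $\mu$ is $n$-rectifiable if and only if it is concentrated on a Borel set that meets $\calL^n$-almost every fibre of $\varphi$ in a countable set.
\end{theorem}

A set of finite $\calH^n$ measure is separable and, by the coarea inequality, meets almost every fibre in a finite set.
Thus Theorem~\ref{thm-rect} contains \cite[Theorem~1.1]{BW}.
Countability of the fibres, in contrast, gives no upper bound on the size of a set, as graphs of arbitrary Borel maps show.

Theorem~\ref{thm-rect} is the atomic case of our main result, which says that $\mu$ is, at all small scales, as large as the product of Lebesgue measure with its slice.

\begin{theorem}\label{thm-main}
Let $X$, $\varphi$ and $\mu$ be as in Theorem~\ref{thm-rect}.
For $\mu$-a.e.\ $x\in X$ there is a $K\geq1$ such that, for all sufficiently small $r>0$,
\begin{equation}\label{main}
K^{-1}\mu(B(x,r/K))\leq r^n\mu_{\varphi(x)}(B(x,r))\leq K\mu(B(x,7r)).
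\end{equation}
\end{theorem}

If $x$ is an atom of its slice, the second inequality says that $\mu$ has positive lower $n$-density at $x$.
For $\mu=\restrict{\calH^n}{E}$ this is the density theorem on which \cite{BW} rests.
We have not tried to optimise the number $7$.

\subsection{Consequences of Theorem~\ref{thm-main}}

For $s\geq0$ let $\Theta^{*s}(\mu,x)$ and $\Theta_*^s(\mu,x)$ be the upper and lower limits of $\mu(B(x,r))/(2r)^s$ as $r\to0$.
We use the following standard fact \cite[2.10.19]{Fed}:
\begin{equation}\label{density}
\Theta^{*s}(\mu,\cdot)<t\text{ on }E\quad\Longrightarrow\quad\mu(E)\leq C_s\,t\,\calH^s(E).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-rect}]
As $r\to0$, $\mu_{\varphi(x)}(B(x,r))$ tends to the finite number $\mu_{\varphi(x)}(\{x\})$.
By \eqref{main}, $\Theta^{*n}(\mu,x)=0$ for $\mu$-a.e.\ $x\notin R$, and \eqref{density} gives the claim about $E$.

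Let $R'\subset R$ be Borel.
The measure $\restrict\mu{R'}$ has slices $\restrict{\mu_y}{R'}$ and satisfies the hypotheses of Theorem~\ref{thm-main}.
So its lower and upper $n$-densities are positive and finite almost everywhere.
By \cite[Theorem~1.2]{BL}, a measure with this property and $n$ independent Alberti representations is $n$-rectifiable.
Taking for $R'$ the intersections of $R$ with the sets $X_k$ of Definition~\ref{def-AR} shows that $\restrict\mu R$ is $n$-rectifiable.

Finally, $R$ meets each fibre in a countable set, and it has full measure if $\mu$ is $n$-rectifiable.
Conversely, if $\mu$ is concentrated on a set with almost all fibres countable, then almost every slice is atomic and $\mu(X\setminus R)=0$.
\end{proof}

The next statement is immediate from \eqref{main}.

\begin{corollary}\label{cor-dim}
In the setting of Theorem~\ref{thm-main}, the following hold for $\mu$-a.e.\ $x$.
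For every $s\geq0$, the densities $\Theta^{*n+s}(\mu,x)$ and $\Theta^{*s}(\mu_{\varphi(x)},x)$ are both zero, both positive and finite, or both infinite.
The same is true of the lower densities. Moreover,
\[
\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r}=n+\liminf_{r\to0}\frac{\log\mu_{\varphi(x)}(B(x,r))}{\log r},
\]
and likewise with $\limsup$.
\end{corollary}

It was known that the left hand side is at least $n$; see \cite{DMR,BKO}.
H\'era, Keleti and M\'ath\'e \cite{HKM} proved a Fubini theorem for Hausdorff dimension in Euclidean space modulo sets that are null on all $n$-dimensional Lipschitz graphs.
Here only curves are available, and the space may contain no $n$-dimensional surfaces at all.

Since \eqref{main} loses only a constant, it applies to Hausdorff measure as well as dimension, and yields a converse to the coarea inequality.

\begin{corollary}\label{cor-coarea}
Let $s\geq0$ and let $E$ be a Borel subset of a complete separable metric space with $\calH^{n+s}(E)<\infty$.
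Suppose that $\restrict{\calH^{n+s}}{E}$ has $n$ $\varphi$-independent Alberti representations.
Then a Borel set $S\subset E$ is $\calH^{n+s}$-null if and only if $\calH^s(S\cap\varphi^{-1}(y))=0$ for $\calL^n$-a.e.\ $y$.
\end{corollary}

\begin{proof}
The forward implication is the coarea inequality \cite[Theorem~1.1]{EH}.
The measure $\mu=\restrict{\calH^{n+s}}{E}$ has finite upper $(n+s)$-density almost everywhere \cite[2.10.19]{Fed}.
By Corollary~\ref{cor-dim} and \eqref{density}, $\mu_y\ll\calH^s$ for a.e.\ $y$.
The converse now follows from \eqref{slices}.
\end{proof}

If $(U,\varphi)$ is an $n$-dimensional chart in a Lipschitz differentiability space, then the measure restricted to $U$ has $n$ $\varphi$-independent Alberti representations \cite[Theorem~6.6]{Bat15}.
All of the above therefore applies to charts.
In particular, the dimension of the measure exceeds that of the chart by exactly the dimension of the slices, and a chart is $n$-rectifiable precisely when $\varphi$ is countable-to-one outside a null set.

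There is a similar criterion for the metric currents of Ambrosio and Kirchheim \cite{AK}.

\begin{corollary}\label{cor-currents}
A metric $n$-current $\TT$ of finite mass in a complete separable metric space is rectifiable if and only if, for each Lipschitz map $\varphi$ into $\R^n$, $\|\TT\|$ is concentrated on a Borel set that meets almost every fibre of $\varphi$ in a countable set.
\end{corollary}

\begin{proof}
Necessity follows from the coarea inequality.
By Schioppa \cite{Sch}, $\|\TT\|$ splits into countably many restrictions, each with $n$ independent Alberti representations with respect to some Lipschitz map.
Apply Theorem~\ref{thm-rect} to each of them.
\end{proof}

This is in the spirit of the rectifiable slices theorems for flat chains \cite{Whi} and normal currents \cite{AK}, but nothing is assumed about $\partial\TT$.
In Euclidean space, Tasso \cite{Tas} has obtained criteria for measures and metric currents whose slices are atomic for a set of projections of positive measure.
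Theorem~\ref{thm-rect} uses a single map.

\subsection{Outline of the proof of Theorem~\ref{thm-main}}

The argument of \cite{BW} starts from a scale at which a ball is known to have large measure, and passes to larger scales using a quantitative form of \cite{DR}.
Without an assumption on the size of $\mu$ there is no such starting scale.
Further, an estimate at a single scale leaves a small exceptional set, and these sets cannot simply be summed over all scales.
We therefore treat all scales at once.

Suppose that some balls have been marked in each fibre of $\varphi$.
For $x\in X$ and $r>0$, consider the proportion of points $y$ within distance about $r$ of $\varphi(x)$ for which a marked ball in $\varphi^{-1}(y)$ comes within distance $Lr$ of $x$.
Here $L$ is a large constant.
We show that a smoothed version of this proportion behaves, under $\mu$ and as $r\to0$, like a supermartingale.
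The heat equation expresses its increments as a divergence plus terms of a favourable sign, and the divergence is removed by integrating by parts along the curves.
Moving along a curve changes the distance to the marked balls, but this costs only a fraction $1/L$ of what is gained by shrinking $r$.

The integration by parts is carried out in Section~\ref{sec-prelim} and the supermartingale inequality is proved in Section~\ref{sec-fronts}.
In Section~\ref{sec-lemmas} we deduce a covering lemma and a packing lemma, which give the two halves of \eqref{main} in Section~\ref{sec-main}.

We take from \cite{BW} the step of extending fragments to curves in a Banach space.
Monotonicity along the heat flow is a known way of excluding concentration; see \cite{BCT} and, recently, \cite{FT}.
Finding Lipschitz pieces by a stopping time and a square function is also a classical idea; compare \cite{Jon}.
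The proof of Theorem~\ref{thm-main} does not rely on these works, nor on \cite{DR} or singular integrals, and it reproves $\varphi_\#\mu\ll\calL^n$ on the way.

\section{Preliminaries}\label{sec-prelim}

Balls are closed, and $\lambda B$ is the ball with the same centre as $B$ and $\lambda$ times its radius.
We write $|A|$ for the Lebesgue measure of $A\subset\R^n$ and use the Hilbert--Schmidt norm on matrices.
The letter $C$ denotes constants that depend only on $n$ unless stated otherwise.

\subsection{Alberti representations}

A \emph{curve fragment} is a $1$-Lipschitz map $\gamma$ from a nonempty compact set $\dom\gamma\subset[0,1]$ into $X$.
Fragments are metrised by the Hausdorff distance of their graphs.
A \emph{cone} is a set $\{v\in\R^n:v\cdot w\geq c|v|\}$ with $|w|=1$ and $c<1$.
Cones $C_1,\dots,C_n$ are \emph{independent} if every choice of vectors $v_i\in C_i\setminus\{0\}$ is linearly independent.

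\begin{definition}\label{def-AR}
An \emph{Alberti representation} of $\mu$ is a finite Borel measure $\eta$, concentrated on injective fragments, with $\mu\ll\int\restrict{\calH^1}{\gamma}\intd\eta(\gamma)$.
We say that $\mu$ has \emph{$n$ $\varphi$-independent Alberti representations} if $X$ is a countable union of Borel sets $X_k$ with the following property.
There are Alberti representations $\eta_{k,1},\dots,\eta_{k,n}$ of $\restrict\mu{X_k}$ and independent cones $C_{k,1},\dots,C_{k,n}$ such that
\[
(\varphi\circ\gamma)'(t)\in C_{k,i}\setminus\{0\}\qquad\text{for $\eta_{k,i}$-a.e.\ $\gamma$ and a.e.\ }t\in\gamma^{-1}(X_k).
\]
\end{definition}

From now on $X$, $\varphi$ and $\mu$ are as in Theorem~\ref{thm-main}.
Embed $X$ isometrically into a separable Banach space $\XX$ and extend $\varphi$ to a Lipschitz map on $\XX$.
After multiplying $\varphi$ by a constant we may assume that it is $1$-Lipschitz.
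All balls will be taken in $\XX$.

Let $\Pi$ be the space of $1$-Lipschitz curves $[0,1]\to\XX$ with the uniform metric.
Extend each fragment to an element of $\Pi$, affinely across the gaps in its domain and by constants at the two ends.
This extension map is continuous.
Let $\eta$ be the sum of the images of the $\eta_{k,i}$ under it, with positive weights chosen so that $\eta$ is finite. Set
\[
m=\eta\times\restrict{\calL^1}{[0,1]},\qquad\pi(\gamma,t)=\gamma(t),\qquad\nu=\pi_\#m,\qquad v(\gamma,t)=(\varphi\circ\gamma)'(t),
\]
with $v=0$ where the derivative does not exist.
Let $M$ be the density of $\pi_\#(v\otimes v\,m)$ with respect to $\nu$.
It is a field of positive semidefinite matrices.

\begin{lemma}\label{lem-M}
We have $\mu\ll\nu$, and $M(x)$ is invertible for $\mu$-a.e.\ $x$.
\end{lemma}

\begin{proof}
Fragments are $1$-Lipschitz, so a Borel set $S\subset X_k$ is $\mu$-null as soon as, for some $i$, $\gamma^{-1}(S)$ is null for $\eta_{k,i}$-a.e.\ $\gamma$.
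This gives $\mu\ll\nu$.

On $S=X_k\cap\{\det M=0\}$ choose a Borel unit vector field $\zeta\in\ker M$.
Then $\zeta(\gamma(t))\cdot v(\gamma,t)=0$ for $m$-a.e.\ $(\gamma,t)\in\pi^{-1}(S)$.
By independence of the cones, $S$ is the union of the sets $S_i=\{x\in S:\zeta(x)^\perp\cap C_{k,i}=\{0\}\}$.
For $\eta_{k,i}$-a.e.\ $\gamma$ and a.e.\ $t\in\gamma^{-1}(S_i)$, the derivative of $\varphi\circ\gamma$ is a nonzero element of $C_{k,i}$ orthogonal to $\zeta(\gamma(t))$, which is impossible.
So $\gamma^{-1}(S_i)$ is null and $\mu(S_i)=0$.
\end{proof}

For the rest of the article fix $0<\varepsilon<1$ and set
\[
Y=\Bigl\{x\in X:M(x)\geq\varepsilon\operatorname{Id},\ \varepsilon\leq\frac{\intd\mu}{\intd\nu}(x)\leq\frac1\varepsilon\Bigr\}.
\]
These sets exhaust $\mu$ as $\varepsilon\to0$, so it suffices to prove \eqref{main} almost everywhere in $Y$.
Define $\xi(\gamma,t)=M(\gamma(t))^{-1}v(\gamma,t)$ if $\gamma(t)\in Y$ and $\xi=0$ otherwise, so that $|\xi|\leq1/\varepsilon$.
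For every bounded Borel field $b$ of $n\times n$ matrices on $\XX$,
\begin{equation}\label{span}
\int(b\circ\pi)v\cdot\xi\intd m=\int_Y\tr b\intd\nu,
\qquad
\int|(b\circ\pi)v|^2\intd m\geq\varepsilon\int_Y|b|^2\intd\nu.
\end{equation}

\subsection{Integration by parts along the curves}

In the next statement $W_k$ is a vector field living at scale $2^{-k}$, and $b_k$ is its derivative with respect to $\varphi$ up to an error $\sigma_k$.
The sum of the $W_k$ is not uniformly Lipschitz.
Only a square function is assumed to be bounded.

\begin{proposition}\label{prop-ibp}
For every $\theta>0$ the following holds for all sufficiently large $k_0$ and all $k_1\geq k_0$.
For $k_0\leq k\leq k_1$ let $W_k\colon\XX\to\R^n$ and $b_k\colon\XX\to\R^{n\times n}$ be Lipschitz and let $a_k,\sigma_k\colon\XX\to[0,\infty)$ be Borel, with
\begin{equation}\label{square}
\sum_k(a_k^2+\sigma_k)\leq1.
\end{equation}
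Suppose that, for every $\gamma\in\Pi$ and a.e.\ $t$,
\begin{equation}\label{series}
|(W_k\circ\gamma)'-b_kv|\leq\sigma_k,
\qquad
2^k|W_k|+|b_k|+\sigma_k+2^{-k}|(b_k\circ\gamma)'|\leq a_k,
\end{equation}
where functions on $\XX$ are evaluated at $\gamma(t)$.
Then there is a Borel set $Y'\subset Y$ with $\nu(Y\setminus Y')\leq\theta$ and
\[
\biggl|\int_{Y'}\sum_k\tr b_k\intd\nu\biggr|\leq\frac1\varepsilon\int_{Y'}\sum_k\sigma_k\intd\nu+\theta.
\]
\end{proposition}

\begin{proof}
Set all of these functions to zero for other values of $k$.
Let $W=\sum_kW_k$ and $S_l=\sum_{k\leq l}b_k$.
For $\Lambda\geq1$, to be chosen, let $\tau(x)$ be the first $l$ with $|S_l(x)|>\Lambda$, and define
\[
S^\Lambda=S_{\min\{\tau,k_1\}},\qquad Y'=Y\cap\{\tau=\infty\}.
\]
Then $|S^\Lambda|\leq\Lambda+1$, and $|S^\Lambda|>\Lambda$ on $Y\setminus Y'$.

Fix $\gamma\in\Pi$ and regard everything as a function on $[0,1]$.
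Let $\E_l$ be the conditional expectation onto dyadic intervals of length $2^{-l}$, with $\E_\infty$ the identity, and let $\beta(\gamma)=\|v-\E_{k_0-1}v\|_2$.

\emph{Step 1: interactions between scales.}
By \eqref{series}, $|W_k'|\leq a_k$.
So on a dyadic interval of length $2^{-k}$, $|W_k|$ is at most $2^{1-k}$ times the mean of $a_k$.
For $l<k$, apply this at the two ends of each dyadic interval of length $2^{-l}$ to get
\begin{equation}\label{fine}
|\E_lW_k'|\leq4\cdot2^{l-k},\qquad\|\E_lW_k'\|_2^2\leq8\cdot2^{l-k}\|a_k\|_2^2.
\end{equation}
The oscillation of $S_l$ on a dyadic interval of length $2^{-l}$ is at most $\sum_{k\leq l}2^{k-l}\E_la_k\leq2$.
For $l\geq k_0-1$ put
\[
\omega_l=\sum_{k\leq l}2^{k-l}\E_la_k+\sum_{k>l}|\E_lW_k'|.
\]
Then $\omega_l\leq6$ and $\|\omega_l\|_2\leq C\sum_k2^{-|k-l|/2}\|a_k\|_2$.
By Young's inequality and \eqref{square}, $\sum_l\|\omega_l\|_2^2\leq C$.

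\emph{Step 2: $Y\setminus Y'$ is small.}
Let $\vartheta_k=W_k'-b_kv$ and $h=\sum_k(b_kv+\E_k\vartheta_k)$.
For $k>l$, the $k$th term of $h$ has conditional expectation $\E_lW_k'$. Therefore
\begin{equation}\label{mart}
\Bigl|\E_lh-(\E_lS_l)(\E_lv)-\sum_{k\leq l}\E_k\vartheta_k\Bigr|\leq\omega_l.
\end{equation}
Since $|\E_l\vartheta_l|\leq\omega_l$ and $|\E_lS_l-\E_{l-1}S_{l-1}|\leq\omega_l+\omega_{l-1}$, it follows that, for $l\geq k_0$,
\[
|\E_lh-\E_{l-1}h|\leq|\E_{l-1}S_{l-1}|\,|\E_lv-\E_{l-1}v|+C(\omega_l+\omega_{l-1}).
\]
Also $|\E_{k_0-1}h|\leq\omega_{k_0-1}$.
Let $T$ be the first $l\geq k_0$ with $|\E_lS_l|>\Lambda+2$.
This is a dyadic stopping time, and $T\geq\tau$ by the bound on the oscillation of $S_l$.
Orthogonality of martingale differences and Doob's inequality give
\[
\Bigl\|\sup_{k_0\leq l\leq T}|\E_lh|\Bigr\|_2\leq C(1+\Lambda\beta).
\]
Using \eqref{mart} with $l=\min\{\tau,k_1\}\leq T$,
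\[
|S^\Lambda v|\leq\sup_{k_0\leq l\leq T}|\E_lh|+\sum_k\E_k\sigma_k+C+(\Lambda+1)\sup_{l\geq k_0}|v-\E_lv|.
\]
The last supremum has $L^2$ norm at most $3\beta$, again by Doob's inequality.
The sum has $L^2$ norm at most $2$, because for $u\geq0$ we have $\int u\sum_k\E_k\sigma_k=\int\sum_k\sigma_k\E_ku\leq\int\sup_k\E_ku\leq2\|u\|_2$.
Thus $\|S^\Lambda v\|_2^2\leq C(1+\Lambda^2\beta^2)$.
Integrating over $\gamma$ and using \eqref{span},
\begin{equation}\label{bad}
\nu(Y\setminus Y')\leq\frac C\varepsilon\Bigl(\frac{\eta(\Pi)}{\Lambda^2}+\int\beta^2\intd\eta\Bigr).
\end{equation}

\emph{Step 3: cancellation.}
Let $w=\E_TW'$.
By Step 1 and \eqref{square} we have $|\E_lW'|\leq|\E_lS_l|+C$, and $|\E_lS_l|\leq\Lambda+C$ for $l\leq T$.
Hence $|w|\leq C\Lambda$.
Moreover $w=W'$ on $\gamma^{-1}(Y')$, where $T=\infty$.
For $j=\lfloor k_0/2\rfloor$ we have $\E_jw=\E_jW'$, which is at most $C2^{-k_0/2}$ by \eqref{fine}.
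As $\xi$ vanishes outside $\gamma^{-1}(Y)$,
\[
\biggl|\int_{\gamma^{-1}(Y')}W'\cdot\xi\intd t\biggr|
\leq C\Lambda\|\xi-\E_j\xi\|_1+\frac C\varepsilon2^{-k_0/2}+\frac{C\Lambda}\varepsilon\calL^1(\gamma^{-1}(Y\setminus Y')).
\]
Integrate over $\gamma$.
By dominated convergence, $\int\beta^2\intd\eta$ and $\int\|\xi-\E_j\xi\|_1\intd\eta$ tend to zero as $k_0\to\infty$, and neither depends on the given functions.
In view of \eqref{bad} we may choose first $\Lambda$ and then $k_0$ so large that $\nu(Y\setminus Y')\leq\theta$ and
\[
\biggl|\int_{\pi^{-1}(Y')}W'\cdot\xi\intd m\biggr|\leq\theta.
\]
Finally $|W'-\sum_kb_kv|\leq\sum_k\sigma_k$, so the claim follows from \eqref{span} with $b=1_{Y'}\sum_kb_k$.
\end{proof}

\section{A supermartingale inequality}\label{sec-fronts}

We consider functions of a point $x\in\XX$, a point $y\in\R^n$ and a scale.
The operators $\nabla$ and $\Div$ and all convolutions act on $y$.
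Given $\gamma\in\Pi$, a dot denotes the derivative in $t$ after substituting $x=\gamma(t)$, with the other variables held fixed.

\begin{definition}\label{def-front}
Let $C_0,L\geq1$.
A \emph{front of speed $L$} consists of nonnegative functions $f,s,e$ of $(x,y,\ell)\in\XX\times\R^n\times(0,\infty)$ with the following properties.
\begin{enumerate}
\item There is a finite Borel partition of $\R^n$ such that, for $y$ in each piece, $f,s,e$ are independent of $y$ and are $C^1$ functions, with bounded derivatives, of $\ell$ and finitely many Lipschitz functions of $x$.
\item $f\leq1$, $s+e\leq C_0$ and $\ell\,\partial_\ell f=s-e$.
\item For every $\gamma\in\Pi$ and a.e.\ $t$, we have $\ell|\dot f|\leq s/L$ and $\ell|\dot s+\dot e|\leq C_0\sqrt{s+e}$ for all $y$ and $\ell$.
\end{enumerate}
\end{definition}

One should think of $f$ as the indicator of a set that expands at speed $L$ as $\ell$ increases, with $e$ recording any part that is removed.
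The first condition only serves to justify the chain rule and differentiation under the integral.
In both of our applications $C_0$ is an absolute constant, and in this section $C$ may depend on it.

Let $p(z)=(4\pi)^{-n/2}\exp(-|z|^2/4)$ and $\kappa(z)=c_n(1-|z|^2)_+^4$, with $\int\kappa=1$.
A subscript $r$ on a kernel denotes its dilate, as in $p_r=r^{-n}p(\cdot/r)$.
For a function $u(x,y,\ell)$ define
\[
\bar u_r(x,y)=\int p_r(y-y')\,u\bigl(x,y',\sqrt{|y-y'|^2+r^2}\bigr)\intd y',
\qquad
\av u_r(x)=(\kappa_r*\bar u_r)(x,\varphi(x)).
\]

\begin{proposition}\label{prop-front}
There is an $L=L(n,C_0,\varepsilon)\geq1$ such that for every $\theta>0$ there exist $\delta,\Lambda>0$ for which every front of speed $L$ satisfies the following.
\begin{enumerate}
\item\label{front-cover} If $f=0$ for $\ell\geq\delta$, then
\[
\int_Y\liminf_{r\to0}\av f_r\intd\nu\leq\theta+C\int_Y\int_0^\delta\av e_r\dlog r\intd\nu.
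\]
\item\label{front-pack} If $e=0$, then
\[
\nu\Bigl(\Bigl\{x\in Y:\int_0^\delta\av s_r(x)\dlog r>\Lambda\Bigr\}\Bigr)\leq\theta.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We often omit the subscript $r$.

\emph{Step 1: the heat equation.}
Write $w=y-y'$ and $\ell=\sqrt{|w|^2+r^2}$, and set
\[
q=\bar f,\qquad\jj=-\int\frac wr\,p_r(w)f(x,y',\ell)\intd y',\qquad g=|\jj|^2+\bar s+\bar e.
\]
Then $0\leq q\leq1$, $|\jj|\leq\sqrt{2n}$ and $g\leq C$.
We have $r\partial_rp_r=-\Div(wp_r)$, $2r^2\nabla p_r=-wp_r$, $r\partial_r\ell+w\cdot\nabla\ell=\ell$ and $2r|\nabla\ell|\leq\ell$.
These give
\begin{equation}\label{heat}
r\partial_rq=r\Div\jj+\bar s-\bar e,\qquad|2r\nabla q-\jj|\leq\bar s+\bar e.
\end{equation}
Since $r,|w|\leq\ell$, Definition~\ref{def-front} and Jensen's inequality give
\begin{equation}\label{slow}
r|\dot q|+r|\dot\jj|\leq2\bar s/L,\qquad r|\dot g|\leq C\sqrt g.
\end{equation}
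Let $N=3+\sqrt{2n}$ and $\Phi(q)=Nq-q^2$, so that $q\leq\Phi(q)\leq N$ and $N-2\leq\Phi'(q)\leq N$.
By \eqref{heat},
\begin{align*}
r\partial_r\Phi(q)
&=r\Div(\Phi'(q)\jj)+2r\nabla q\cdot\jj+\Phi'(q)(\bar s-\bar e)\\
&\geq r\Div(\Phi'(q)\jj)+|\jj|^2-|\jj|(\bar s+\bar e)+(N-2)\bar s-N\bar e\\
&\geq r\Div(\Phi'(q)\jj)+g-2N\bar e.
\end{align*}
Now define
\[
U=\kappa_r*\Phi(q),\qquad G=\kappa_r*g,\qquad H=-(z\kappa_r(z))*\Phi(q)+r\kappa_r*(\Phi'(q)\jj).
\]
As $r\partial_r\kappa_r=-\Div(z\kappa_r)$, we obtain
\begin{equation}\label{bellman}
\Div H\leq r\partial_rU-G+2N\kappa_r*\bar e.
\end{equation}

\emph{Step 2: bounds on $H$ and $G$.}
Let $\tilde\kappa=c_n(1-|z|^2)_+^5/10$.
Then $-z\kappa_r=r^2\nabla\tilde\kappa_r$, so the first term of $H$ equals $r^2\tilde\kappa_r*\nabla\Phi(q)$.
By \eqref{heat}, $r|\nabla\Phi(q)|+|\Phi'(q)\jj|\leq C\sqrt g$.
The derivatives of $\kappa$ and $\tilde\kappa$ of order at most two are bounded by $C\sqrt\kappa$, and the Cauchy--Schwarz inequality gives $(\sqrt\kappa)_r*\sqrt g\leq C\sqrt G$.
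Combining these facts with \eqref{slow} and $g\leq C\sqrt g$,
\begin{equation}\label{size}
r^{-1}|H|+|\nabla H|+r|\nabla^2H|+r|\nabla\dot H|+r|\nabla G|+r|\dot G|\leq C\sqrt G.
\end{equation}
Here $\nabla\dot H$ is estimated from the original formula for $H$, with $\nabla$ falling on the kernels.
That formula and \eqref{slow} also give the linear bound
\begin{equation}\label{Hdot}
|\dot H|\leq C\kappa_r*(r|\dot q|+r|\dot\jj|)\leq CG/L.
\end{equation}

\emph{Step 3: damping.}
From now on we evaluate $U,G,H$ and their derivatives at $y=\varphi(x)$, so that they become functions on $\XX$.
A prime denotes the full derivative along $\gamma$; for example $H'=(\nabla H)v+\dot H$.
Let $0<\lambda\leq1/L$, let $k_1\geq k_0$, and put $\delta=2^{-k_0}$ and $r_1=2^{-k_1-1}$. For $0<r\leq\delta$ set
\[
\chi_r=\exp\Bigl(-\lambda\int_r^\delta G_\rho\dlog\rho\Bigr),
\qquad
D_r=\int_r^\delta\frac r\rho\,\chi_\rho G_\rho\dlog\rho.
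\]
Then $\chi_r$ is nondecreasing in $r$, $D_r\leq C$, and
\begin{equation}\label{Z}
\int_{r_1}^\delta D_r\dlog r\leq Z:=\int_{r_1}^\delta\chi_rG_r\dlog r=\frac{1-\chi_{r_1}}\lambda.
\end{equation}
By \eqref{size}, the monotonicity of $\chi$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{chi}
r|\chi_r'|\leq C\lambda\chi_r\int_r^\delta\frac r\rho\sqrt{G_\rho}\dlog\rho\leq C\lambda\sqrt{\chi_rD_r}.
\end{equation}
For $k_0\leq k\leq k_1$ let $I_k=[2^{-k-1},2^{-k}]$ and
\[
W_k=\int_{I_k}\chi H\dlog r,\qquad b_k=\int_{I_k}\chi\nabla H\dlog r,\qquad Z_k=\int_{I_k}(\chi G+D)\dlog r.
\]
Note that $Z_k\leq C$ and $\sum_kZ_k\leq2Z\leq2/\lambda$.
From \eqref{size}, \eqref{Hdot} and \eqref{chi},
\begin{gather*}
|W_k'-b_kv|\leq\int_{I_k}\bigl(\chi|\dot H|+|\chi'||H|\bigr)\dlog r\leq CZ_k/L,\\
2^k|W_k|+|b_k|+2^{-k}|b_k'|\leq C\sqrt{Z_k}.
\end{gather*}
So \eqref{series} holds with $\sigma_k=CZ_k/L$ and $a_k=C\sqrt{Z_k}$.
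After multiplying $W_k,b_k,a_k,\sigma_k$ by $\lambda/C$, so does \eqref{square}.

Fix $L$ so large that $\varepsilon^{-1}\sum_k\sigma_k\leq Z/2$, and let $\theta'>0$.
If $k_0$ is large, depending on $\theta'$ and $\lambda$ but not on the front or on $k_1$, Proposition~\ref{prop-ibp} gives a set $Y'$ with $\nu(Y\setminus Y')\leq\theta'$ and
\[
-\int_{Y'}\sum_k\tr b_k\intd\nu\leq\frac12\int_{Y'}Z\intd\nu+\theta'.
\]
On the other hand, multiply \eqref{bellman} by $\chi$ and integrate in $r$.
Since $U\partial_r\chi\geq0$,
\[
\sum_k\tr b_k\leq U_\delta-\chi_{r_1}U_{r_1}-Z+2N\int_0^\delta\av e_r\dlog r.
\]
Together these give
\begin{equation}\label{super}
\int_{Y'}\Bigl(\chi_{r_1}U_{r_1}+\frac{1-\chi_{r_1}}{2\lambda}\Bigr)\intd\nu
\leq\int_Y\Bigl(U_\delta+2N\int_0^\delta\av e_r\dlog r\Bigr)\intd\nu+\theta'.
\end{equation}

\emph{Step 4: conclusion.}
Choose $\theta'=\theta/(N+2)$, and take $\lambda\leq\min\{1/L,1/(2N)\}$ with $4\lambda(N\nu(Y)+\theta')\leq\theta'$.
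Put $\Lambda=1/\lambda$.

In case \ref{front-cover} we have $U_\delta=0$.
Since $U\leq N$, the integrand on the left of \eqref{super} is at least $U_{r_1}\geq\av f_{r_1}$.
Adding the integral over $Y\setminus Y'$ costs at most $\theta'$, and Fatou's lemma as $k_1\to\infty$ gives the claim.

In case \ref{front-pack} the right hand side of \eqref{super} is at most $N\nu(Y)+\theta'$.
Where $\int_{r_1}^\delta\av s_r\intd r/r>\Lambda$ we have $\chi_{r_1}\leq1/2$, because $G\geq\av s$.
So these points form a subset of $Y$ of measure at most $2\theta'$.
Let $k_1\to\infty$.
\end{proof}

\section{Two lemmas}\label{sec-lemmas}

Let $\Psi\colon\R\to[0,1]$ be the $C^2$ function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, with $\Psi'(u)=-30u^2(1-u)^2$ on $[0,1]$.
It satisfies
\begin{equation}\label{Psi}
|\Psi'|\leq C\sqrt\Psi,\qquad|\Psi''|\leq C\sqrt{|\Psi'|}.
\end{equation}
We build two fronts from $\Psi$.
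In both, $C_0$ is an absolute constant that does not depend on the speed, and we let $L$ be given by Proposition~\ref{prop-front} for this $C_0$.
The index $\alpha$ always runs over a finite set.

The first lemma shows that a set is small if its fibres can be covered cheaply.

\begin{lemma}\label{lem-cover}
For every $\theta>0$ there is a $\delta>0$ such that, for all balls $B_\alpha$ of radii $0<R_\alpha\leq\delta$ and all Borel sets $A_\alpha\subset\R^n$,
\[
\mu\Bigl(Y\cap\bigcup_\alpha\bigl(B_\alpha\cap\varphi^{-1}(A_\alpha)\bigr)\Bigr)
\leq\theta+C_\varepsilon\sum_\alpha\frac{|A_\alpha|}{R_\alpha^n}\,\mu(2B_\alpha).
\]
Here $C_\varepsilon$ depends only on $n$ and $\varepsilon$.
\end{lemma}

\begin{proof}
By outer regularity we may assume that the $A_\alpha$ are open.
Let $j(\alpha)$ be the integer $j$ with $2^{-j-1}<R_\alpha\leq2^{-j}$.
Let $d_j(x,y)$ be the distance from $x$ to the union of those $B_\alpha$ with $j(\alpha)=j$ and $y\in A_\alpha$.
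If there are none, the index $j$ is omitted from the sums below. Put
\[
\rho_j=\frac{2^{-j}}{8L},\qquad u_j=\frac\ell{\rho_j},\qquad w_j=\frac{d_j/L-\ell}{\rho_j},\qquad\psi=\sum_j\Psi(u_j-1)\Psi(w_j),
\]
and define $f=1-\exp(-\psi)$ and
\[
s=\exp(-\psi)\sum_ju_j\Psi(u_j-1)|\Psi'(w_j)|,
\qquad
e=\exp(-\psi)\sum_ju_j|\Psi'(u_j-1)|\Psi(w_j).
\]
Then $\ell\,\partial_\ell f=s-e$.
Only indices with $u_j<2$ contribute, and these satisfy $\sum_ju_j\leq4$.
Hence $s+e\leq C$.
Since $\ell|\dot w_j|\leq u_j/L$, we have $\ell|\dot f|\leq s/L$ and $\ell|\dot\psi|\leq C$.
By \eqref{Psi} and the Cauchy--Schwarz inequality with weights $u_j$,
\[
\ell|\dot s|\leq Cs+C\exp(-\psi)\sum_{u_j<2}u_j\sqrt{\Psi(u_j-1)|\Psi'(w_j)|}\leq C\sqrt s,
\]
and in the same way $\ell|\dot e|\leq C\sqrt e$.
So $(f,s,e)$ is a front of speed $L$, and $f=0$ for $\ell\geq\delta$.

If $x\in B_\alpha$, $y\in A_\alpha$ and $\ell\leq\rho_{j(\alpha)}$, then $\psi\geq1$ and $f\geq1/2$.
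As $A_\alpha$ is open, $\liminf_{r\to0}\av f_r\geq1/2$ on $B_\alpha\cap\varphi^{-1}(A_\alpha)$.

The $j$th term of $e$ vanishes unless $\rho_j\leq\ell\leq2\rho_j$ and $d_j<3L\rho_j<2^{-j-1}$. Thus
\[
e(x,y,\ell)\leq C\sum_\alpha1_{2B_\alpha}(x)\,1_{A_\alpha}(y)\,1_{[\rho_{j(\alpha)},2\rho_{j(\alpha)}]}(\ell).
\]
For $\ell=\sqrt{|w|^2+r^2}$ we have $r\leq\ell$ and $p_r(w)\leq Cr\ell^{-n-1}$. Therefore
\[
\int_0^\delta\av e_r(x)\dlog r
\leq C\sum_\alpha1_{2B_\alpha}(x)|A_\alpha|\int_0^{2\rho_{j(\alpha)}}\frac{\intd r}{\rho_{j(\alpha)}^{n+1}}
\leq CL^n\sum_\alpha\frac{|A_\alpha|}{R_\alpha^n}1_{2B_\alpha}(x).
\]
The lemma follows from Proposition~\ref{prop-front}\ref{front-cover}, applied with $\varepsilon\theta/2$, because $\mu$ and $\nu$ agree on $Y$ up to a factor $1/\varepsilon$.
\end{proof}

The second lemma concerns families of balls that are disjoint over each fibre.

\begin{lemma}\label{lem-pack}
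For every $\theta>0$ there are $\delta,\Lambda>0$ with the following property.
Let $x_\alpha\in\XX$, $0<\rho_\alpha\leq\delta$, and let $A_\alpha\subset B(\varphi(x_\alpha),\rho_\alpha/10)$ be Borel.
Suppose that, for each $y\in\R^n$, the balls $B(x_\alpha,L\rho_\alpha)$ with $y\in A_\alpha$ are pairwise disjoint. Then
\[
\mu\Bigl(\Bigl\{x\in Y:\sum_\alpha\frac{|A_\alpha|}{\rho_\alpha^n}1_{B(x_\alpha,\rho_\alpha/10)}(x)>\Lambda\Bigr\}\Bigr)\leq\theta.
\]
\end{lemma}

\begin{proof}
Put $w_\alpha=(d(x,x_\alpha)/L+\ell)/\rho_\alpha$ and
\[
f=1-\sum_\alpha1_{A_\alpha}(y)\Psi(w_\alpha),\qquad s=\sum_\alpha1_{A_\alpha}(y)\frac\ell{\rho_\alpha}|\Psi'(w_\alpha)|,\qquad e=0.
\]
At any $(x,y,\ell)$ at most one index has $y\in A_\alpha$ and $w_\alpha<1$, and that index satisfies $\ell\leq\rho_\alpha$.
Hence $0\leq f\leq1$, $\ell\,\partial_\ell f=s\leq C$ and $\ell|\dot f|\leq s/L$, while \eqref{Psi} gives $\ell|\dot s|\leq C\sqrt s$.
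So this is a front of speed $L$.

Let $x\in B(x_\alpha,\rho_\alpha/10)$, $\rho_\alpha/20\leq r\leq\rho_\alpha/10$, $y\in B(\varphi(x),r)$ and $y'\in A_\alpha$.
Then $|y-y'|\leq3\rho_\alpha/10$, so $p_r(y-y')\geq\rho_\alpha^{-n}/C$.
For $\ell=\sqrt{|y-y'|^2+r^2}$ we have $1/20\leq\ell/\rho_\alpha\leq w_\alpha\leq1/2$, so the $\alpha$th term of $s(x,y',\ell)$ is at least $1/C$.
Summing over $\alpha$,
\[
\sum_\alpha\frac{|A_\alpha|}{\rho_\alpha^n}1_{B(x_\alpha,\rho_\alpha/10)}(x)\leq C\int_0^\delta\av s_r(x)\dlog r.
\]
Now apply Proposition~\ref{prop-front}\ref{front-pack} with $\varepsilon\theta$.
\end{proof}

\section{The main argument}\label{sec-main}

We first recover the existence of the slices.
Let $A\subset\R^n$ be Borel with $|A|=0$, let $\theta>0$ and take $\delta$ from Lemma~\ref{lem-cover}.
Finitely many balls of radius $\delta$ cover all but $\theta$ of $\mu$, so the lemma gives $\mu(Y\cap\varphi^{-1}(A))\leq2\theta$.
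As $\theta$ and $\varepsilon$ are arbitrary, $\varphi_\#\mu\ll\calL^n$.
The disintegration theorem now provides a Borel family of finite measures $\mu_y$ satisfying \eqref{slices}.

Fix a countable dense set $\mathcal D\subset X$.
For each inequality in \eqref{main} we select balls in the fibres as in Vitali's covering theorem, and then apply one of the two lemmas.

\begin{proof}[Proof of the second inequality in \eqref{main}]
Let $\theta,\lambda>0$ and take $\delta$ from Lemma~\ref{lem-cover}.
For each ball $B$ with centre in $\mathcal D$ and rational radius $R\leq\delta/3$ let
\[
F_B=\{y\in\R^n:R^n\mu_y(B)>\lambda\mu(6B)\},
\]
and let $S$ be the union of the sets $B\cap\varphi^{-1}(F_B)$.

Consider finitely many of these balls $B_1,B_2,\dots$, with radii $R_1\geq R_2\geq\cdots$, and define recursively
\[
A_\alpha=F_{B_\alpha}\setminus\bigcup\{A_\beta:\beta<\alpha,\ B_\beta\cap B_\alpha\neq\emptyset\}.
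\]
For each $y$, the balls $B_\alpha$ with $y\in A_\alpha$ are disjoint, and so
\[
\sum_\alpha\frac{|A_\alpha|}{R_\alpha^n}\mu(6B_\alpha)\leq\frac1\lambda\sum_\alpha\int_{A_\alpha}\mu_y(B_\alpha)\intd y\leq\frac{\mu(X)}\lambda.
\]
Each point of $B_\alpha\cap\varphi^{-1}(F_{B_\alpha})$ lies in $3B_\beta\cap\varphi^{-1}(A_\beta)$ for some $\beta\leq\alpha$.
Apply Lemma~\ref{lem-cover} to the balls $3B_\alpha$ and let the finite family increase.
We obtain $\mu(Y\cap S)\leq\theta+C_\varepsilon\mu(X)/\lambda$, which is at most $2\theta$ for large $\lambda$.

Let $x\in Y\setminus S$ and $r<\delta/4$.
Choose $B$ with centre within $r/20$ of $x$ and radius between $21r/20$ and $11r/10$.
Then $B(x,r)\subset B$ and $6B\subset B(x,7r)$.
Since $\varphi(x)\notin F_B$,
\[
r^n\mu_{\varphi(x)}(B(x,r))\leq\lambda\mu(B(x,7r)).
\]
As $\theta$ is arbitrary, this proves the inequality almost everywhere in $Y$.
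\end{proof}

The other inequality needs one more idea.
Lemma~\ref{lem-pack} bounds a sum outside a small set, whereas we need to integrate that sum.
We therefore stop selecting balls wherever the sum has become large.

\begin{proof}[Proof of the first inequality in \eqref{main}]
Let $\theta,\lambda>0$ and take $\delta,\Lambda$ from Lemma~\ref{lem-pack}.
For $z\in\mathcal D$ and $\rho\leq\delta$ an integer power of $2$, let
\[
F_{z,\rho}=\bigl\{y\in B(\varphi(z),\rho/10):\lambda\rho^n\mu_y(B(z,3L\rho))<\mu(B(z,\rho/20))\bigr\},
\]
and let $S$ be the union of the sets $B(z,\rho/20)\cap\varphi^{-1}(F_{z,\rho})$.

Consider finitely many pairs $(z_\alpha,\rho_\alpha)$ with $\rho_1\geq\rho_2\geq\cdots$.
Write $F_\alpha=F_{z_\alpha,\rho_\alpha}$ and $B_\alpha=B(z_\alpha,L\rho_\alpha)$.
Let $\zeta_\alpha\colon\XX\to[0,1]$ be $20/\rho_\alpha$-Lipschitz, equal to $1$ on $B(z_\alpha,\rho_\alpha/20)$ and to $0$ outside $B(z_\alpha,\rho_\alpha/10)$.
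We will choose $A_\alpha\subset F_\alpha$ satisfying the disjointness hypothesis of Lemma~\ref{lem-pack}, and set
\[
h_\alpha=\sum_{\beta\leq\alpha}\rho_\beta^{-n}|A_\beta|\zeta_\beta,\qquad h_0=0.
\]
For any such choice, and for fixed $x$ and $\rho$, the sets $A_\beta$ with $\rho_\beta=\rho$ and $\zeta_\beta(x)>0$ are disjoint subsets of $B(\varphi(x),\rho/5)$.
So the terms with $\rho_\beta=\rho$ add up to a function that is bounded by $C$ and is $C/\rho$-Lipschitz.
Summing over dyadic $\rho$, we find $C_1=C_1(n)$ such that each term of $h_\alpha$ is at most $C_1$ and $h_{\alpha-1}$ is $C_1/\rho_\alpha$-Lipschitz.

Now define $A_\alpha=\emptyset$ if $h_{\alpha-1}(z_\alpha)>\Lambda+C_1$, and otherwise
\[
A_\alpha=F_\alpha\setminus\bigcup\{A_\beta:\beta<\alpha,\ B_\beta\cap B_\alpha\neq\emptyset\}.
\]
Let $h$ be the last of the functions $h_\alpha$.
Lemma~\ref{lem-pack} gives $\mu(Y\cap\{h>\Lambda\})\leq\theta$.
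Moreover $h\leq\Lambda+3C_1$ everywhere.
Indeed, if $\alpha$ is the last index whose term is nonzero at $x$, then $d(x,z_\alpha)\leq\rho_\alpha$ and
\[
h(x)\leq h_{\alpha-1}(x)+C_1\leq h_{\alpha-1}(z_\alpha)+2C_1\leq\Lambda+3C_1.
\]

Let $x\in B(z_\alpha,\rho_\alpha/20)\cap\varphi^{-1}(F_\alpha)$.
If $h_{\alpha-1}(z_\alpha)>\Lambda+C_1$, then $h(x)>\Lambda$.
Otherwise $x\in3B_\beta\cap\varphi^{-1}(A_\beta)$ for some $\beta\leq\alpha$.
The points of the second kind have measure at most
\[
\sum_\beta\int_{A_\beta}\mu_y(3B_\beta)\intd y
\leq\frac1\lambda\sum_\beta\frac{|A_\beta|}{\rho_\beta^n}\mu(B(z_\beta,\rho_\beta/20))
\leq\frac1\lambda\int h\intd\mu
\leq\frac{\Lambda+3C_1}\lambda\mu(X).
\]
Taking $\lambda$ large and letting the finite family increase, we obtain $\mu(Y\cap S)\leq2\theta$.

Let $x\in Y\setminus S$ and $r<\delta$.
Choose a power $\rho$ of $2$ with $4L\rho\leq r<8L\rho$, and $z\in\mathcal D$ with $d(x,z)\leq\rho/40$.
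Then $\varphi(x)$ belongs to $B(\varphi(z),\rho/10)$ but not to $F_{z,\rho}$. Hence
\[
\lambda r^n\mu_{\varphi(x)}(B(x,r))\geq\lambda\rho^n\mu_{\varphi(x)}(B(z,3L\rho))\geq\mu(B(z,\rho/20))\geq\mu\Bigl(B\Bigl(x,\frac r{320L}\Bigr)\Bigr).
\]
As $\theta$ is arbitrary, the inequality holds almost everywhere in $Y$.
Letting $\varepsilon\to0$ completes the proof of Theorem~\ref{thm-main}.
\end{proof}

\end{document}
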